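\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mI}{\mathcal I}
\newcommand{\mH}{\mathcal H}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\du}{\mathrm{du}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sk}{\mathrm{sk}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Embeddings with bounded distortion]{On the number of isotopy classes of embeddings with bounded distortion}
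\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the embeddings of a closed manifold in a Euclidean space, or in a closed simply connected manifold, under a bound on the bilipschitz constant. Gromov showed in 1978 that in the metastable range the number of isotopy classes grows at most polynomially with this bound. We prove polynomial growth, for PL and for topological isotopy, in every codimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $M$ and $N$ be closed PL manifolds of dimensions $m$ and $n$. The manifold $M$ may be disconnected or non-orientable. We fix PL embeddings of $M$ and $N$ in Euclidean spaces and use the induced distances. A map $f\colon M\to N$ is \emph{$L$-bilipschitz} if
\[
L^{-1}d(x,x')\leq d(f(x),f(x'))\leq L\,d(x,x')\qquad\text{for all }x,x'\in M.
\]
Another choice of distances, for instance Riemannian ones on smooth manifolds, multiplies $L$ by a constant. We ask how many isotopy classes contain an $L$-bilipschitz embedding.

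This question goes back to Gromov \cite{Gr78}. He found that the $L$-Lipschitz maps to a compact simply connected manifold represent polynomially many homotopy classes (see also \cite{MW}). In the metastable range $2n>3m+3$, an embedding is determined up to isotopy by the map that it induces on deleted products \cite{Hae,Weber}. Gromov combined these facts to get a polynomial bound for embeddings in that range. In codimension two, on the other hand, a single value of $L$ allows infinitely many knots. This leaves the codimensions
\[
3\leq n-m\leq (m+3)/2,
\]
where the deleted product no longer classifies embeddings. Finding the growth there is part of Gromov's programme of quantitative topology \cite{Gr99}.

To our knowledge no polynomial bound for general $M$ was available in these codimensions. We recall from the discussion in \cite{CDMW} that two weaker statements are known to experts. One is that the number of topological isotopy classes is finite for each $L$. The other is that embedding calculus \cite{GW,GK} gives a polynomial bound if second derivatives are bounded as well. We use neither. Komendarczyk, Koytcheff and Manin \cite{KKM} estimate the Milnor invariants of links of spheres in terms of thickness, with and without bilipschitz control. With thickness alone they find that the growth can be exponential.

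Our method has a parallel in the work of Fresse, Turchin and Willwacher \cite{FTW}. To a smooth embedding modulo immersions they attach a Maurer--Cartan element in a complex of hairy graphs, whose hairs are labelled by a model of $M$. In codimension at least three this element is a finite sum of trees, and it determines the isotopy class up to finitely many possibilities \cite[Corollary~1.3, Proposition~5.1]{FTW}. Thus the list of trees is fixed by $M$, and the embedding enters only through finitely many coefficients. If these were integers bounded by a power of $L$, then counting embeddings would amount to counting lattice points.

Their theorem cannot be applied as it stands. Its finite ambiguity is not uniform, and it depends on tangential data that a bilipschitz bound does not control. They suggest, however, that their invariant might be recovered from the complement together with Alexander duality on the chain level. Our argument also involves these two ingredients. We construct integer tree coefficients, we bound them, and we show that they leave no ambiguity at all.

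\subsection{Main results}
From now on we assume that
\[
N\text{ is simply connected},\qquad n\geq5,\qquad q:=n-m\geq3 .
\]

\begin{thm}\label{thm:main}
There is a number $a=a(M,N)$ such that, for every $L\geq2$, the $L$-bilipschitz embeddings $M\to N$ fall into at most $L^a$ ambient isotopy classes. Those of them that are PL fall into at most $L^a$ PL ambient isotopy classes.
\end{thm}

The \emph{distortion} of an embedding $f$ is the product $\Lip(f)\Lip(f^{-1})$.

\begin{cor}\label{cor:Rn}
The embeddings $M\to\R^n$ of distortion at most $L$ fall into at most $L^a$ ambient isotopy classes, for some $a=a(M,n)$ and all $L\geq2$. The same holds for PL embeddings and PL ambient isotopy.
\end{cor}

To an embedding $f$ we associate a finite diagram of simply connected spaces $T_f$. It consists of the blocks of a regular neighborhood, their sphere bundles, the exterior, and $N$ itself (see Section~\ref{ss:T}). By a classical result of surgery theory, Theorem~\ref{thm:main} reduces to the following statement.

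\begin{thm}\label{thm:diagrams}
There is a number $a$ such that, for every $L\geq2$, the $L$-bilipschitz embeddings can be divided into at most $L^a$ sets with the following property. If $f$ and $f'$ are in the same set, then there is a weak equivalence $T_f\to T_{f'}$ whose component $N\to N$ is homotopic to the identity.
\end{thm}

The proof has a geometric half and an algebraic half. The geometric half shows that Alexander duality contracts the chains of $T_f$ onto a complex $A$ of bounded rank, by operators whose size is polynomial in $L$. The algebraic half transfers the homotopy type of $T_f$ along this contraction. The result is a tower, specified by boundedly many integers of polynomial size. These integers are indexed by rooted trees with hairs labelled by $A$.

The tower is a truncated form of the homology towers of Bousfield--Kan and Dror--Dwyer \cite{BK,DD}. The use of polynomial functions on simplicial lattices follows Ekedahl \cite{Ek}. Carrying a chain contraction through a tower is also the basic idea of effective homology, as in \cite{CKMVW}.

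\subsection{Range of validity}
Theorem~\ref{thm:main} is false in codimension two. It is also false for smooth isotopy of smooth embeddings outside the metastable range, and a power of $L$ cannot be replaced by a slower function. We recall the examples in Section~\ref{s:examples}. In the metastable range the smooth and PL classifications agree, so we recover Gromov's bound there.

We do not determine the optimal exponent $a$, and we do not treat manifolds with boundary.

\subsection{Plan of the paper}
In Section~\ref{s:prelim} we state the results that we quote from geometric topology, and we set up homological algebra with polynomial bounds. We construct the tower in Section~\ref{s:tower}. In Section~\ref{s:proofs} we establish Alexander duality with bounds and complete the proofs. Section~\ref{s:examples} contains the examples.

\section{Preliminaries}\label{s:prelim}

\subsection{Generalities}\label{ss:gen}
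Chain complexes are $\Z$-graded, bounded below, and free over $\Z$. The top degree of a bounded complex $A$ is written $\dim A$. We write $C_*X$ for the normalized chains of a simplicial set $X$. When convenient, we identify $C_*X$ with the Moore subcomplex of $\Z X$ by the normalization projector. For a chain complex $E$, let $K(E)$ be the simplicial abelian group whose $j$-simplices are the chain maps $C_*\Delta^j\to E$. Then $\pi_jK(E)=H_jE$ for $j\geq0$, and simplicial maps $X\to K(E)$ are the same as chain maps $C_*X\to E$.

A \emph{diagram} is a functor on a fixed finite poset $\mI$. Maps and homotopies of diagrams are natural. Weak equivalences, connectivity, skeleta and homology are taken objectwise. A diagram of spaces is \emph{cellular} if it is built from cells each of which is born at some $i\in\mI$ and is present exactly at the objects $i'\geq i$. If $T$ is cellular of dimension at most $n$, then an $(n+1)$-connected map $Y'\to Y$ induces a bijection $[T,Y']\to[T,Y]$ in the homotopy category of diagrams. This is ordinary obstruction theory, applied cell by cell.

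\subsection{The diagram of an embedding}\label{ss:T}
A bilipschitz embedding $f$ is tame (compare \cite{LV}). Indeed, let $u$ be a PL map of a $2$-disc to a chart of $N$. The differences $f(x)-u(w)$ form a Lipschitz image of a set of dimension $m+2<n$. Hence almost all translates of $u$ avoid $f(M)$, and $f$ is $1$-LCC. For $n\geq5$ and $q\geq3$, every $1$-LCC embedding of a compact PL manifold is ambient isotopic to a PL embedding \cite{BS}, \cite[Chapter~5]{DV}. We write $f=\psi\circ g$, where $g$ is PL and the homeomorphism $\psi$ is isotopic to the identity. If $f$ is PL we take $\psi=\id$.

Fix a triangulation of $M$. Since $q\geq3$, a regular neighborhood of $g(M)$ is a $q$-block bundle over this triangulation \cite{RS}. Transport it by $\psi$ and call the result $W$. Let $W_\sigma$ be the block over a simplex $\sigma$, let $\dot W_\sigma=W_\sigma\cap\p W$, and let $\Ex$ be the closure of $N\setminus W$. Thus $W_\sigma$ is a ball and $\dot W_\sigma\cong\sigma\times S^{q-1}$.

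Add a maximal element $\infty$ to the poset of nonempty simplices of $M$, and let $\mI$ be the product of the result with $\{0<1\}$. Define a diagram $T_f$ on $\mI$ by
\[
T_f(\sigma,0)=\dot W_\sigma,\quad T_f(\sigma,1)=W_\sigma,\quad T_f(\infty,0)=\Ex,\quad T_f(\infty,1)=N .
\]
This diagram is cellular of dimension $n$. All its spaces are simply connected, because $q\geq3$.

We may replace $W$ by a small derived neighborhood of $f(M)$, in a triangulation for which the blocks are subcomplexes. This makes $W_\sigma$ as close to $f(\sigma)$ as we wish. It does not change $T_f$ up to weak equivalence, since both versions include as equivalences in the diagram formed by the spaces $W_\sigma\setminus f(M)$, $W_\sigma$, $N\setminus f(M)$ and $N$.

\begin{thm}[Browder, Casson, Haefliger, Sullivan, Wall; Hudson]\label{thm:wall}
Let $g,g'\colon M\to N$ be PL embeddings, with regular neighborhoods $W,W'$ and exteriors $\Ex,\Ex'$. Suppose that there is a homotopy equivalence of triads $\phi\colon(N;W,\Ex)\to(N;W',\Ex')$, homotopic to the identity of $N$, such that $\phi g\simeq g'$ in $W'$. Then $g$ and $g'$ are PL ambient isotopic.
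\end{thm}

Indeed, the mapping cylinder of $\phi$ is a Poincar\'e embedding of $M\times[0,1]$ in $N\times[0,1]$, induced by $g$ and $g'$ at the two ends. There is no torsion condition, since $N$ is simply connected. The relative form of \cite[Theorem~11.3]{Wall} realizes it by a concordance, and concordance implies ambient isotopy in codimension at least three \cite{Hud}.

\subsection{Homological algebra with polynomial bounds}\label{ss:moderate}
All objects below depend on $L\geq2$ and on an $L$-bilipschitz embedding $f$. A \emph{constant} is a number independent of $L$ and $f$. It may depend on $M$, on $N$, and on the degrees and levels $t$ under consideration. The notation $O(\cdot)$ refers to such constants.

Our chain complexes have bases, and each basis element $s$ has a \emph{size} $|s|\geq1$. For a chain $x=\sum a_ss$ we set
\[
\|x\|=\max\Bigl(1,\ \sum|a_s|,\ \max_{a_s\neq0}|s|\Bigr).
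\]
A number, or the size of a chain, attached to an input $x$ is \emph{moderate} if it is at most $(L\|x\|)^a$ for a constant $a$. If there is no input, this means at most $L^a$. A map is moderate if its values are. For a linear map it suffices to check this on basis elements. Composites of moderate maps are moderate. We require all differentials to be moderate, and all degrees to be bounded below by a constant.

A diagram of complexes is \emph{free} if each basis element is born at some $i\in\mI$ and is present, with the same size, exactly at the objects $i'\geq i$. It is \emph{small} if moreover all sizes are $1$, and the number and the degrees of the basis elements are bounded by a constant. A small diagram is specified by boundedly many moderate integers. So for given $L$ it takes at most $L^a$ values as $f$ varies.

A \emph{system} $C$ is a sequence of diagrams $C^t$, defined for all levels $t$ beyond some constant, with moderate chain maps $C^{t+1}\to C^t$. We suppress these maps from the notation. A single diagram is a constant system, and a system of complexes is the case of a one-point poset.

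\begin{defn}
A system $C$ is \emph{moderately acyclic} if for all $t$ and $j$ there is a constant $t'\geq t$ such that, at each object, every $j$-cycle of $C^{t'}$ is the boundary in $C^t$ of a chain of moderate size.

A free system $C$ is \emph{moderately finite} if there are a small diagram $A$ and a moderate chain map $p\colon C\to A$ whose cone is moderately acyclic.
\end{defn}

An extension of two moderately acyclic systems, split by the bases, is moderately acyclic: fill first in the quotient and then in the subsystem.

\begin{lemma}\label{lem:contraction}
\begin{enumerate}
\item Let $C$ be moderately acyclic. For all $t$ and $D$ there is a constant $t'$ such that every moderate chain map $u\colon F\to C^{t'}$ from a free diagram has a moderate null-homotopy in $C^t$, defined in degrees $\leq D$.
\item Let $p\colon C\to A$ exhibit $C$ as moderately finite. For all $t$ and $D>\dim A$ there are a constant $t'$, a moderate chain map $\iota\colon A\to C^t$, and moderate maps $h\colon C^{t'}_j\to C^t_{j+1}$ for $j\leq D$, such that
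\[
dh+hd=\iota p-\id .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose levels $t=t_{D+1}\leq t_D\leq t_{D-1}\leq\cdots$, down to the lowest degree, so that the $j$-cycles of $C^{t_j}$ have moderate fillings in $C^{t_{j+1}}$. Let $t'$ be the last of them. Define the homotopy $\Sigma$ by induction on the degree. For a basis element $s$ of degree $j$, born at $i$, let $\Sigma s$ be a moderate filling of the cycle $u(s)-\Sigma ds$ of $C^{t_j}(i)$. Extend by naturality.

(2) The cone of $p$ consists of pairs $(a,c)$, with $d(a,c)=(da+pc,-dc)$. It is free, so (1) gives a null-homotopy of its structure map from level $t'$ to level $t$, in degrees $\leq D+1$. Write the second component of this homotopy as $\iota a+hc$. The homotopy relation then reads $d\iota=\iota d$ and $dh+hd=\iota p-\id$.
\end{proof}

\begin{lemma}\label{lem:cones}
Let $u\colon C\to C'$ be a moderate map of free systems, where $C'$ is moderately finite.
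\begin{enumerate}
\item If $\Cone(u)$ is moderately acyclic, then $C$ is moderately finite.
\item If $C$ is moderately finite, then so is $\Cone(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p'\colon C'\to A'$ be the given map. In case (1), the cone of $p'u$ is, up to moderate homotopy equivalence, an extension of the cones of $u$ and $p'$.

In case (2), take $p\colon C\to A$, and take $\iota$ and $h$ from Lemma~\ref{lem:contraction} with $D$ larger than $\dim A$ and $\dim A'$. Put $v=p'u\iota\colon A\to A'$. At high levels $p'uh$ is a homotopy between $vp$ and $p'u$. This holds in all degrees, since $A'$ vanishes above $D$. We obtain a moderate map from $\Cone(u)$ to the small diagram $\Cone(v)$. Its cone is an extension of the cones of $p$ and $p'$, up to a shift.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $R$ be a system of complexes, and let $\mH$ be a finitely generated graded abelian group, independent of $f$ and $L$, with a word norm. Suppose that there are compatible homomorphisms $\cl\colon H_*(R^t)\to\mH$ with the following properties.
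\begin{enumerate}
\item[(a)] The norm of $\cl(z)$ is moderate, for cycles $z\in R^t$.
\item[(b)] For each $t$ there is a constant $t'$ such that every cycle $z\in R^{t'}$ with $\cl(z)=0$ has a moderate filling in $R^t$.
\item[(c)] For each $t$, each generator of $\mH$ is the class of a moderate cycle of $R^t$.
\end{enumerate}
Then $R$ is moderately finite.
\end{lemma}

\begin{proof}
Fix a finite sum $A$ of complexes of the forms $\Z$ and $\Z\xrightarrow{k}\Z$ with $H_*A=\mH$. By (c) and (b) there is, for each $t$, a moderate chain map $\iota_t\colon A\to R^t$ that induces a section of $\cl$.

Fix a high level $t''$. For $t\leq t''$ let $K^t$ be the cone of the composite of $\iota_{t''}$ with $R^{t''}\to R^t$. Let $t'\leq t''$ be associated to $t$ by (b), and consider a cycle $(z,a)$ of $K^{t'}$. The cycle $a$ has class zero, so it has a moderate filling in the fixed complex $A$. Subtracting a moderate boundary, we may assume $a=0$. By (a), subtracting the boundary of a moderate cycle of $A$ achieves $\cl(z)=0$. Then (b) fills our cycle in $K^t$.

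The proof of Lemma~\ref{lem:contraction}(1) uses only finitely many levels, and here they do not depend on $t''$. So for $t''$ large the map $R^{t''}\to K^t$ has a moderate null-homotopy in degrees $\leq\dim A+1$. Its component in $A$ is, up to sign, a moderate chain map $p\colon R^{t''}\to A$ that induces $\cl$.

Finally let $(a,z)$ be a cycle of $\Cone(p)$. Then $\cl(z)=0$, so by (b) we may assume $z=0$, after lowering the level to some $t\geq t''$. The cycle $a$ differs from $p\iota_t(a)$ by a boundary in $A$, and this gives a moderate filling.
\end{proof}

\subsection{Lipschitz chains}
For a subset $V$ of a polyhedron, let $\mS V$ be the simplicial set of Lipschitz singular simplices in $V$. If $V$ is open, or a subpolyhedron, then $\mS V$ has the homotopy type of $V$. Unless stated otherwise, the size of a simplex is $|s|=\max(1,\Lip s)$. Natural operators, such as the normalization projector and the Eilenberg--Zilber maps and homotopies, are moderate.

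Let $Z$ be a fixed finite simplicial complex. Its $k$-fold edgewise subdivision $Z_k$ has $O(k^{\dim Z})$ simplices. After scaling by $k$, only finitely many shapes of simplices and of stars occur, independently of $k$ \cite{EG}. We regard the simplicial chains of $Z_k$ as Lipschitz chains. If $Z$ is a closed manifold we do the same with the cellular chains of the dual cell decomposition.

The next lemma is a chain version of the deformation theorem of Federer and Fleming.

\begin{lemma}\label{lem:deform}
There are a chain map $\ap$ from $C_*\mS Z$ to the simplicial chains of $Z_k$, and a chain homotopy from $\ap$ to the identity, with the following properties.
\begin{enumerate}
\item On a chain $x$, both produce chains of size polynomial in $k\|x\|$, supported within distance $O(1/k)$ of the support of $x$.
\item Both preserve subcomplexes of $Z_k$, and $\ap$ is the identity on simplicial chains.
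\end{enumerate}
If $Z$ is a closed PL manifold, there are likewise a chain map $\du$ to the cellular chains of the dual decomposition, and a homotopy, satisfying \textup{(1)}.
\end{lemma}

\begin{proof}
We may work with unnormalized chains. Call a singular simplex \emph{fine} if its diameter is at most a sufficiently small constant times $1/k$. A simplex $s$ is cut into fine pieces by $O(\log(2k|s|))$ barycentric subdivisions. Hence the deformation onto small chains of \cite[Proposition~2.21]{Hat} has polynomial size, and it preserves supports. It remains to treat a fine simplex $s$.

Assign to each point of $Z$ a vertex of $Z_k$ at which its barycentric coordinate is maximal. The vertices assigned to the corners of $s$ span a face of the carrier of every point of $s$. This defines $\ap(s)$, and the linear homotopy gives the chain homotopy. Subcomplexes are preserved. A chain map on simplicial chains that preserves the augmentation and all subcomplexes is the identity, which proves (2).

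For $\du$, let $\tau(s)$ be the simplex spanned by the vertices whose open stars contain the image of $s$. It can only grow when $s$ is replaced by a face. The closed dual cell of $\tau(s)$ is therefore an acyclic carrier for $s$. These carriers have finitely many combinatorial types, so we obtain a chain map $\du$ with bounded coefficients on fine simplices. Both $s$ and $\du(s)$ lie in the open star of $\tau(s)$, which is star-shaped. Coning inductively in these stars gives the homotopy.
\end{proof}

\section{Polynomial towers and hairy trees}\label{s:tower}

\subsection{Truncation by weight}
A \emph{simplicial lattice} is a simplicial abelian group that is finitely generated and free in each degree. Let $Y$ be a simplicial subset of a product $\Lambda_1\times\dots\times\Lambda_r$ of simplicial lattices, and give the linear forms on $\Lambda_b$ a positive integer weight $w_b$. Let $F_c(Y_j)$ be the space of functions $Y_j\to\Q$ that are restrictions of polynomials of weight at most $c$. Let $J_cY\subset\Z Y$ be the annihilator of these functions, and put
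\[
P_cY=\Z Y/J_cY .
\]
If we choose integer coordinates on the $\Lambda_b$, then an element of $P_cY$ is determined by its \emph{moments}, that is, by its values on the monomials of weight at most $c$. In particular $P_cY$ is a simplicial lattice. The construction is natural for maps that are linear on each factor $\Lambda_b$.

A \emph{polynomial tower}, with its \emph{top weight}, is defined inductively. The point is a polynomial tower of top weight $1$. Let $Y$ be a polynomial tower of top weight $w'$, let $w\geq w'$, and let $\Lambda\to P_wY$ be a surjection of simplicial lattices with connected kernel $B$. Then
\begin{equation}\label{eq:ext}
Y^+=Y\times_{P_wY}\Lambda ,
\end{equation}
with weight $w$ on the new factor $\Lambda$, is a polynomial tower of top weight $w$. It is a principal $B$-bundle over $Y$.

We use Quillen's connectivity theorem \cite[Theorem~6.12]{Qui}. It says that if $I$ is an ideal in a simplicial commutative ring, generated by a regular sequence in each degree, and $H_0I=0$, then
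\begin{equation}\label{eq:quillen}
H_j(I^b)=0\qquad\text{for }j<b .
\end{equation}
This applies to the augmentation ideal $I\subset\Z B$ of a connected simplicial lattice $B$.

\begin{prop}\label{prop:trunc}
Let $Y$ be a polynomial tower of top weight $w$, and let $c\geq0$. Then $H_j(J_cY)=0$ for $j\leq c/w$. Hence $\Z Y\to P_cY$ is an isomorphism on $H_j$ for $j\leq c/w$.
\end{prop}

\begin{proof}
For the point we have $J_c=0$. Assume the result for $Y$ and consider $Y^+$ as in \eqref{eq:ext}. Put $e=\lfloor c/w\rfloor$.

Fix a simplicial degree, which we omit from the notation. A linear section of $\Lambda\to P_wY$ identifies $Y^+$ with $Y\times B$. The linear forms on $\Lambda$ become sums of a linear form on $B$ and a function in $F_w(Y)$. Therefore
\[
F_c(Y^+)=\sum_{b=0}^{e}F_{c-wb}(Y)\otimes\{\text{polynomials of degree}\leq b\text{ on }B\}.
\]
Choose a basis $\beta_1,\beta_2,\dots$ of $B$. Let $S_b\subset\Z B$ be spanned by the monomials of degree $b$ in the elements $[\beta_i]-1$. Then $\Z B=S_0\oplus\dots\oplus S_e\oplus I^{e+1}$. The functions dual to these monomials are products of binomial coefficients, of degree $b$, and they vanish on $I^{e+1}$. It follows that
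\[
J_cY^+=\bigoplus_{b=0}^{e}\bigl(J_{c-wb}Y\otimes S_b\bigr)\ \oplus\ \bigl(\Z Y\otimes I^{e+1}\bigr).
\]

Now filter $J_cY^+$ by its intersections with the simplicial submodules $I^b\cdot\Z Y^+$. The identification
\[
I^b\cdot\Z Y^+/I^{b+1}\cdot\Z Y^+=\Z Y\otimes I^b/I^{b+1}
\]
does not depend on the section, so it is simplicial. By the formula above, our filtration has the quotients $J_{c-wb}Y\otimes I^b/I^{b+1}$ for $0\leq b\leq e$, and it ends with $I^{e+1}\cdot\Z Y^+$.

By induction $J_{c-wb}Y$ has no homology in degrees $\leq e-b$. By \eqref{eq:quillen}, $I^b/I^{b+1}$ has no homology in degrees $<b$. So their tensor product has none in degrees $\leq e$. Finally, filter $I^{e+1}\cdot\Z Y^+$ by the skeleta of $Y$. The bundle is trivial over each simplex, so the quotients are sums of suspensions of $I^{e+1}$. They too have no homology in degrees $\leq e$.
\end{proof}

\subsection{Construction of the tower}
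We return to the conventions of Section~\ref{ss:moderate}. Suppose that we have the following data for each $f$:
\begin{itemize}
\item an inverse sequence $X^t$ of diagrams of simplicial sets, with sizes on the simplices, such that faces and degeneracies are moderate and $C_*X$ is a moderately finite free system;
\item a simply connected cellular diagram $T$ of dimension at most $n$, with compatible morphisms $T\to X^t$ in the homotopy category that induce a pro-isomorphism on homology at each object.
\end{itemize}
By Section~\ref{ss:gen}, these morphisms lift uniquely to $\sk_jX^t$ for $j>n$.

\begin{thm}\label{thm:tower}
There are a constant $t$, a diagram of simplicial sets $Y$, and a map $y\colon\sk_{n+1}X^t\to Y$ with the following properties.
\begin{enumerate}
\item The composite $T\to Y$ is $(n+2)$-connected.
\item The simplices of $Y$ are determined by integer coordinates, whose number is bounded in each degree. The coordinates of $y(s)$ are moderate.
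\item For given $L$, the diagram $Y$ with its coordinates takes at most $L^a$ values as $f$ varies, for a constant $a$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $p\colon C_*X\to A$ with $A$ small and with moderately acyclic cone. Then $p$ is a pro-isomorphism on homology, so it induces an isomorphism $H_*T\to H_*A$. Fix a constant $D\geq\dim A+2n+6$.

For $e=2,\dots,n+2$ we construct a diagram $Y_e$ of simply connected polynomial towers of top weight $D^{e-2}$, a constant $t_e$, and a map
\[
y_e\colon\sk_{D-e}X^{t_e}\to Y_e .
\]
They will satisfy (2) and (3), and $T\to Y_e$ will be $e$-connected. The structure maps of $Y_e$ will be linear on each lattice factor, and the coordinates will be linear forms on these factors. We start with $Y_2=*$, which is allowed because $T$ is simply connected.

\emph{The coefficients.} Suppose that $Y_e$ is constructed, with $e\leq n+1$. Put $w=D^{e-1}$, let $\mP$ be the normalized complex of $P_wY_e$, and let $u\colon C_*Y_e\to\mP$ be the projection. By Proposition~\ref{prop:trunc}, $u$ is an isomorphism on homology in degrees $\leq D$. Lemma~\ref{lem:contraction}(2) provides a level $t_{e+1}$, together with $\iota\colon A\to C_*X^{t_e}$ and $h$. Define
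\begin{equation}\label{eq:theta}
\theta_e=u\,y_e\,\iota\colon A\to\mP,\qquad \kappa=u\,y_e\,h .
\end{equation}
The first map is defined because $D-e\geq\dim A$. The second is defined on the chains of $X^{t_{e+1}}$ of degree at most $D-e-1$, where it satisfies
\begin{equation}\label{eq:kappa}
d\kappa+\kappa d=\theta_ep-u\,y_e .
\end{equation}

\emph{The next stage.} Let $E$ be the mapping path complex of $\theta_e$:
\[
E_j=A_j\oplus\mP_j\oplus\mP_{j+1},\qquad d(a,x,x')=(da,\,dx,\,\theta_ea-x-dx').
\]
The projection $E\to\mP$ onto the middle summand is surjective. Its kernel $F$ is the homotopy fiber of $\theta_e$. Put
\[
Y_{e+1}=Y_e\times_{K(\mP)}K(E),\qquad\text{where }K(\mP)=P_wY_e .
\]
By \eqref{eq:kappa}, the triple $(p,\,uy_e,\,\kappa)$ is a chain map to $E$. It defines a lift $y_{e+1}$ of $y_e$ on $\sk_{D-e-1}X^{t_{e+1}}$.

\emph{Connectivity.} We work at one object of $\mI$. The maps $p$ and $u$ and the homotopy $\kappa$ give isomorphisms
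\[
H_{j+1}(Y_e,T)\cong H_jF\qquad\text{for }j\leq e+1 .
\]
So $H_jF=0$ for $j<e$. The vanishing of $H_{-1}F$ implies that $K(E)\to K(\mP)$ is surjective. Its kernel $B=K(F)$ is simply connected. Hence $Y_{e+1}$ is a simply connected polynomial tower of top weight $w$.

Let $\Phi$ be the homotopy fiber of $T\to Y_e$. It is $(e-1)$-connected. The induced map $\Phi\to B$ is, on $\pi_j$, the relative Hurewicz homomorphism
\[
\pi_{j+1}(Y_e,T)\to H_{j+1}(Y_e,T).
\]
This is bijective for $j\leq e$. It is surjective for $j=e+1$, because it factors as
\[
\pi_{e+1}\Phi\to H_{e+1}\Phi\to H_{e+2}(Y_e,T).
\]
Here the first map is onto since $e\geq2$. The second is onto by the Serre spectral sequence, since $Y_e$ is simply connected. Thus $\Phi\to B$ is $(e+1)$-connected, and so is $T\to Y_{e+1}$.

\emph{Bounds.} We regard $\mP$ as the Moore subcomplex of $P_wY_e$ and use the moments as coordinates on it. Together with the basis of $A$, this gives coordinates on $E$. A $j$-simplex of $K(E)$ is determined by its values on the faces of $\Delta^j$. We add the coordinates of these values to those of $Y_e$.

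If $x$ is a chain of $X^{t_e}$ in the domain of $y_e$, then the moments of $uy_e(x)$ are moderate. Indeed, each is a combination, with moderate coefficients, of monomials of bounded degree in moderate integers. Since $p$, $h$ and the face maps are moderate, $y_{e+1}$ satisfies (2).

Since $\iota$ is moderate, the map $\theta_e$ is specified by boundedly many moderate integers, namely the moments of its values on the basis of $A$. The diagram $Y_{e+1}$ and its coordinates are determined by $Y_e$, $A$ and these integers. This proves (3) for $Y_{e+1}$.

To finish, take $Y=Y_{n+2}$ and $t=t_{n+2}$, and restrict $y_{n+2}$.
\end{proof}

\subsection{The coefficients as trees}
The following description is not needed in the proofs, but it explains the relation with \cite{FTW}. Each new coordinate of $y_{e+1}$ is either a coordinate of $p$, or a product of earlier coordinates summed over a chain. Unwinding the recursion, we see that the moments of $\theta_e$ are indexed by rooted trees. The root carries $\iota$, the inner edges carry $h$ or a face operator, and the vertices carry products. The hairs carry coordinates of $p$, which in our application are Alexander dual to cochains of $M$.

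The weight bounds the number of hairs. Proposition~\ref{prop:trunc} shows that this truncation loses nothing in the degrees that matter, and so it plays the part of \cite[Proposition~5.1]{FTW}. The Maurer--Cartan equation is replaced by the condition that $\theta_e$ be a chain map for the differential determined by $\theta_2,\dots,\theta_{e-1}$.

\section{Proof of the main theorems}\label{s:proofs}

\subsection{Neighborhoods of polynomial size}
Let $\pi_M$ and $\pi_N$ be PL retractions onto $M$ and $N$ of compact neighborhoods in their ambient Euclidean spaces. By Kirszbraun's theorem, $f^{-1}$ extends to an $L$-Lipschitz map from $N$ to the ambient space of $M$. Composing with $\pi_M$, we get an $O(L)$-Lipschitz map $r$ to $M$ with $rf=\id$. It is defined on the $L^{-t}$-neighborhood of $f(M)$, for all $t$ beyond a constant. The formula
\[
G_\tau(x)=\pi_N\bigl((1-\tau)x+\tau fr(x)\bigr),\qquad 0\leq\tau\leq1,
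\]
defines near $f(M)$ an $O(L^2)$-Lipschitz homotopy from the inclusion to $fr$. It moves $x$ by $O\bigl(L^2d(x,f(M))\bigr)$. We also write $G$ for its prism operator, so that $\p G+G\p=fr-\id$.

For a simplex $\sigma$ of $M$, let $\Omega^t_\sigma\subset M$ be the set where the barycentric coordinates at the vertices of $\sigma$ have sum at least $1-2^{-t}$. This is a regular neighborhood of $\sigma$, and hence a PL ball. Put $\Omega^t_\infty=M$. Define diagrams $V^t$ of open subsets of $N$ by
\begin{align*}
V^t(\sigma,1)&=\{x\in N: d(x,f(M))<L^{-t},\ r(x)\in\Int\Omega^t_\sigma\},\\
V^t(\infty,1)&=N,\\
V^t(\alpha,0)&=V^t(\alpha,1)\setminus f(M)\qquad\text{for }\alpha=\sigma\text{ or }\infty .
\end{align*}
We have $f^{-1}V^t(\alpha,1)=\Int\Omega^t_\alpha$. For each $t$ there is a constant $b$ such that
\begin{equation}\label{eq:margin}
V^t(\alpha,1)\ \text{contains the $L^{-b}$-neighborhood of}\ V^{t+1}(\alpha,1).
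\end{equation}
We give a simplex $s$ of $\mS V^t(\alpha,1)$ its usual size. A simplex of $\mS V^t(\alpha,0)$ has size
\[
|s|=\max\bigl(1,\ \Lip s,\ 1/d(s,f(M))\bigr).
\]

\begin{lemma}\label{lem:ambient}
The systems $C_*\mS V^t(\alpha,1)$ are moderately finite. If $\alpha=\sigma$, their homology is pro-isomorphic to that of a point.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:criterion}. For $\alpha=\infty$ take $\mH=H_*N$, and use Lemma~\ref{lem:deform} with $k=1$.

For $\alpha=\sigma$ take $\mH=\Z$, with the augmentation. If $t'$ is a large enough constant, then by \eqref{eq:margin} the homotopy $G$ deforms $V^{t'}(\sigma,1)$ into $f(\Omega^{t'}_\sigma)$ inside $V^t(\sigma,1)$. Follow it by the image under $f$ of a fixed PL contraction of $\Omega_\sigma^{t'}$. We get a null-homotopy with a moderate Lipschitz constant, and hence moderate fillings.
\end{proof}

\subsection{Alexander duality with bounds}
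Fix $\alpha$, and let $R^t$ be the cone of $C_*\mS V^t(\alpha,0)\to C_*\mS V^t(\alpha,1)$. A cycle of $R^t$ is a pair $(x,z)$, where $x$ is a chain in $V^t(\alpha,1)$ whose boundary is $-z$ and $z$ avoids $f(M)$. Orient $N$. Alexander duality gives isomorphisms
\begin{equation}\label{eq:AD}
\cl\colon H_j(R^t)\xrightarrow{\cong}H^{n-j}(M,M\setminus\Int\Omega^t_\alpha)=:\mH_j .
\end{equation}
The groups $\mH_j$ do not depend on $f$. They are identified for all $t$, since the $\Omega^t_\sigma$ are nested balls.

\begin{prop}\label{prop:duality}
The system $R$ is moderately finite.
\end{prop}

\begin{proof}
We check the three conditions of Lemma~\ref{lem:criterion}. For an integer $k$, let $\epsilon=O(1/k)$ bound the mesh of $N_k$ and the displacements in Lemma~\ref{lem:deform}. Let $Q\subset N_k$ be the union of the closed simplices that come within $3\epsilon$ of $f(M)$. The dual cell of a simplex not in $Q$ is at distance at least $2\epsilon$ from $f(M)$.

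We identify the dual cellular $j$-chains with the simplicial $(n-j)$-cochains of $N_k$, so that $\p$ corresponds to $\pm\delta$. For a simplicial cochain $\beta$ we write $\hat\beta=\beta\circ\ap$. This is a cochain on Lipschitz chains that extends $\beta$.

\emph{Condition \textup{(a)}.} Let $(x,z)$ be a cycle of $R^{t+2}$. Choose a moderate $k$ so large that $L^2\epsilon$ is much smaller than $1/\|z\|$ and than the margins in \eqref{eq:margin} at the levels $t$ and $t+1$. By Lemma~\ref{lem:deform}, $(x,z)$ differs from $(\du\,x,\du\,z)$ by the boundary of a moderate chain of $R^{t+1}$.

Let $\beta$ be the cochain corresponding to $\du\,x$. The values of $\hat\beta$ are moderate. It vanishes on simplices farther than $3\epsilon$ from the support of $x$. Its coboundary vanishes on simplices farther than $3\epsilon$ from the support of $z$. In particular $\delta\hat\beta$ vanishes on simplices in $f(M)$, and on the prisms $G\tau$ for simplices $\tau$ of $Q$. Thus
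\[
\xi=f^*\hat\beta
\]
is a cocycle of $(M,M\setminus\Int\Omega^{t+1}_\alpha)$ with moderate values. By the description of Alexander duality through dual cells, it represents $\cl(x,z)$. Evaluating $\xi$ on the simplices of a fixed triangulation of this pair proves (a).

\emph{Condition \textup{(b)}.} Suppose that $\cl(x,z)=0$. On the fixed triangulation we can then write $\xi=\delta\gamma_0$, where $\gamma_0$ is a relative cochain with moderate values. Apply Lemma~\ref{lem:deform} to this triangulation, and let $H$ be the homotopy, with $\p H+H\p=\id-\ap$. The cochain $\gamma=\gamma_0\circ\ap+\xi\circ H$ has moderate values and vanishes on $M\setminus\Int\Omega^{t+1}_\alpha$. It satisfies $\delta\gamma=\xi$ on all Lipschitz chains.

Define a simplicial cochain $\eta$ of $N_k$ by
\[
\eta=r^*\gamma-\hat\beta\circ G\ \text{ on }Q,\qquad \eta=0\ \text{ on the other simplices}.
\]
For a simplex $\tau$ of $Q$ we have $\hat\beta(\p G\tau)=0$, and therefore
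\[
\beta(\tau)=\hat\beta(fr\tau)-\hat\beta(G\p\tau)=\delta\eta(\tau).
\]
So $\beta-\delta\eta$ vanishes on $Q$.

The cochain $\eta$ has moderate values. It is supported within $O(L^2\epsilon)$ of $V^{t+1}(\alpha,1)$. With a suitable sign, it therefore corresponds to a moderate dual chain $x'$ in $V^t(\alpha,1)$ such that $z'=\du\,x-\p x'$ stays at distance at least $2\epsilon$ from $f(M)$. Since $1/\epsilon$ is moderate, $z'$ is a moderate chain of $\mS V^t(\alpha,0)$. The pair $(x',z')$ is a filling of $(\du\,x,\du\,z)$ in $R^t$. This proves (b), with $t'=t+2$.

\emph{Condition \textup{(c)}.} Represent a generator of $\mH$ by a fixed simplicial cocycle of $(M,M\setminus\Int\Omega^{t+1}_\alpha)$. Extend it to a cocycle $\gamma$ on Lipschitz chains by Lemma~\ref{lem:deform}. Choose a moderate $k$ for which $L^2\epsilon$ is much smaller than the margin in \eqref{eq:margin}. Let $\beta$ equal $r^*\gamma$ on $Q$ and zero elsewhere.

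Then $\delta\beta$ vanishes on $Q$. So the corresponding dual chain is a moderate chain in $V^t(\alpha,1)$, whose boundary stays at distance at least $2\epsilon$ from $f(M)$. It defines a moderate cycle of $R^t$. Its class is $[f^*r^*\gamma]=[\gamma]$.
\end{proof}

\begin{cor}\label{cor:objectwise}
For each $i\in\mI$ the system $C_*\mS V^t(i)$ is moderately finite.
\end{cor}

\begin{proof}
For $i=(\alpha,1)$ this is Lemma~\ref{lem:ambient}. The system for $(\alpha,0)$ is moderately homotopy equivalent to a shift of the cone of $C_*\mS V^t(\alpha,1)\to R^t$. Apply Proposition~\ref{prop:duality} and Lemma~\ref{lem:cones}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diagrams}}
We make the diagrams $\mS V^t$ free by the bar construction. A $j$-simplex of $X^t(i)$ consists of a chain $i_0\leq\dots\leq i_j\leq i$ in $\mI$ and a $j$-simplex $s$ of $\mS V^t(i_0)$. Its size is that of $s$, and it is born at $i_j$. The projection $X^t\to\mS V^t$ is a weak equivalence of diagrams.

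\emph{The system $C_*X$ is moderately finite.} Filter it by the set of labels $\{i_0,\dots,i_j\}$, using a linear order on these sets that refines inclusion. The filtration is finite and is split by the basis. The quotient belonging to a set $\{l_0<\dots<l_b\}$ is the free diagram generated at $l_b$ by
\[
C_*\bigl(\Delta^b\times\mS V^t(l_0),\ \p\Delta^b\times\mS V^t(l_0)\bigr).
\]
By the Eilenberg--Zilber theorem, this complex is moderately homotopy equivalent to a shift of $C_*\mS V^t(l_0)$. So each quotient is moderately finite by Corollary~\ref{cor:objectwise}. An extension split by the basis is the cone of a moderate map, and Lemma~\ref{lem:cones} gives the claim.

\emph{Comparison with $T_f$.} If the block neighborhood $W$ is thin enough, then $T_f\subset V^t$. By Section~\ref{ss:T} we obtain compatible morphisms $T_f\to X^t$ in the homotopy category. They are weak equivalences at $(\infty,0)$ and $(\infty,1)$. They are pro-isomorphisms on homology at $(\sigma,1)$, by Lemma~\ref{lem:ambient}.

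The homology of the pair $(W_\sigma,\dot W_\sigma)$ is $\Z$ in degree $q$, generated by the block over a vertex of $\sigma$. This block is a disc meeting $f(M)$ transversally in one point. By \eqref{eq:AD} it also generates the homology of $(V^t(\sigma,1),V^t(\sigma,0))$. The five lemma now gives a pro-isomorphism at $(\sigma,0)$.

\emph{Counting.} We can thus apply Theorem~\ref{thm:tower}, and we get $Y$ and $y$ for each $f$. Fix an ordered triangulation of $N$. Regard its simplices as simplices of $X^t(\infty,1)$, with all labels equal to $(\infty,1)$. Put two embeddings in the same set if they have the same $Y$, with the same coordinates, and if their maps $y$ agree on this triangulation. The second condition involves boundedly many moderate integers. So there are at most $L^a$ sets, for a constant $a$.

Let $f$ and $f'$ be in the same set. We have $(n+2)$-connected morphisms
\[
T_f\longrightarrow Y\longleftarrow T_{f'} .
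\]
As $T_f$ is cellular of dimension $n$, there is a map of diagrams $\phi\colon T_f\to T_{f'}$ that makes the triangle commute in the homotopy category. At each object, $\phi$ is an isomorphism on homology in degrees $\leq n+1$, and hence in all degrees. The spaces are simply connected, so $\phi$ is a weak equivalence.

At the object $(\infty,1)$ the two maps $N\to Y(\infty,1)$ agree up to homotopy. They are $(n+2)$-connected, so they induce an injection on $[N,N]$. It follows that $\phi\colon N\to N$ is homotopic to the identity. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:Rn}}
Let $f=\psi g$ and $f'=\psi'g'$ be in the same set of Theorem~\ref{thm:diagrams}. The map $\phi$ is a self-map of $N$, homotopic to the identity. It restricts to homotopy equivalences $W_\sigma\to W'_\sigma$, $\dot W_\sigma\to\dot W'_\sigma$ and $\Ex\to\Ex'$. By gluing, it is a homotopy equivalence of triads $(N;W,\Ex)\to(N;W',\Ex')$. Both $\phi f$ and $f'$ carry each simplex $\sigma$ into the ball $W'_\sigma$, so they are homotopic in $W'$.

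Hence $(\psi')^{-1}\phi\psi$ satisfies the assumptions of Theorem~\ref{thm:wall}, and $g$ is PL ambient isotopic to $g'$. Therefore $f$ and $f'$ are ambient isotopic, and PL ambient isotopic if both are PL. This proves Theorem~\ref{thm:main}.

For the corollary, translate and rescale an embedding $M\to\R^n$ of distortion at most $L$ so that it is $1$-Lipschitz and lies in the interior of a fixed cube. Regard this cube as a face of the boundary $N$ of an $(n+1)$-cube. The embedding is then $L$-bilipschitz as a map to the PL sphere $N$, and we may tame it inside the open face. By Theorem~\ref{thm:main} and its proof, the resulting PL embeddings fall into at most $L^a$ PL isotopy classes in $N$.

Choose a point $*$ outside the face. By general position, a concordance in $N\times[0,1]$ between two of these embeddings can be pushed off $\{*\}\times[0,1]$. It can then be compressed into the product of the open face with $[0,1]$. By \cite{Hud} the two embeddings are ambient isotopic in $\R^n$. \qed

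\section{Examples and applications}\label{s:examples}

\subsection{A lower bound outside the metastable range}
Let $M=S^m\sqcup S^m$. Embed the first sphere in $\R^n$ in the standard way, with a tubular neighborhood $S^m\times D^q$. Embed the second sphere as the graph of a map $u\colon S^m\to S^{q-1}=\p D^q$. If $u$ is $\ell$-Lipschitz, with $\ell\geq1$, this link has distortion $O(\ell)$. The homotopy class of the second component in the complement of the first one, taken in $S^n$, is $[u]\in\pi_m(S^{q-1})$. It is an isotopy invariant.

Take $m=2k-1$ and $n=3k$, with $k$ even, so that $\pi_m(S^{q-1})=\pi_{2k-1}(S^k)$ has an element of infinite order. Precompose it with self-maps of $S^m$. The $\ell$-Lipschitz ones realize all degrees up to a constant multiple of $\ell^m$. We obtain at least $cL^m$ isotopy classes of distortion at most $L$, for some $c>0$ and all large $L$. Together with Corollary~\ref{cor:Rn}, this places the number of classes between two powers of $L$.

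Here $2n=3m+3$. The deleted product invariants of these links differ only by an element of the finite group $\pi_{4k-2}(S^{3k-1})$. So the classes just constructed cannot be counted by the metastable method.

\subsection{Codimension two and smooth isotopy}
Take a smooth knot $\R^m\to\R^n$ that is standard outside the unit ball and maps the unit ball into the unit ball. Insert rescaled copies of it in $j$ well separated small balls, on a flat part of a standard sphere. The result is the $j$-fold connected sum of the knot. Its distortion is bounded independently of $j$, because distortion is invariant under scaling.

If $n-m=2$ and the knot has a nontrivial Alexander polynomial, these sums are pairwise non-isotopic. This is the reason, going back to Gromov, why codimension two must be excluded.

If instead we use Haefliger's knot $S^{4k-1}\subset\R^{6k}$, which has infinite order \cite{Hae2}, the sums are pairwise distinct up to smooth isotopy. They are all trivial up to topological isotopy. Thus no bound on the number of smooth isotopy classes in terms of distortion can hold in all codimensions at least three.

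\end{document}
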